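\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\rH}{\mathrm{H}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\oD}{\overline{D}}
\newcommand{\Dec}{\mathrm{Dec}}

\begin{document}

\title{Hierarchical codes and completely positive sofic entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

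\begin{abstract}
Let $G$ be any countably infinite sofic group and let $0<h\leq\infty$. We construct continuum many $G$-actions of entropy $h$ which have completely positive entropy for every sofic approximation, and which are factors neither of Bernoulli shifts nor of one another. No element of infinite order is needed. Among such actions the factor relation is a universal analytic quasi-order, and isomorphism is neither Borel nor classifiable by countable structures. The assertions which do not mention entropy hold for all countably infinite groups.
\end{abstract}

\section{Introduction}

Let $G$ be a countably infinite group acting by measure-preserving transformations on a standard probability space. When $G$ is sofic, the work of Bowen \cite{Bow10} and of Kerr and Li \cite{KeLi11} assigns to the action an entropy relative to each sofic approximation. The action has completely positive entropy if this number is positive for all of its nontrivial factors. Kerr \cite{Ke14} proved that Bernoulli shifts have this property, and their factors inherit it. We study the actions with completely positive entropy which do not arise in that way.

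For $G=\mathbb{Z}$ the first example is due to Ornstein \cite{Orn73}, and Ornstein and Shields \cite{OS73} found uncountably many. After work of Golodets and Sinel'shchikov \cite{GS00}, such families were obtained for all amenable groups with an element of infinite order by Dooley, Golodets, Rudolph and Sinel'shchikov \cite{DGRS08}. Burton \cite{Bur15} treated sofic groups with a central copy of $\mathbb{Z}$. He asked whether every sofic group has such an action, and whether these actions always resist classification by real numbers. The closest predecessor of this paper is the theorem of Austin and Burton \cite{AB}, which gives uncountably many pairwise nonisomorphic examples for every sofic group with an element of infinite order. The examples in \cite{DGRS08,Bur15,AB} are coinduced from $\mathbb{Z}$, so those arguments say nothing about torsion groups.

We answer both of Burton's questions for all infinite sofic groups. As in \cite{AB}, we work with $G$-processes, meaning shift-invariant probability measures on $A^G$, and with the model-measure sofic entropy of \cite{Aus16}, which bounds sofic entropy from below. For $h\in(0,\infty]$ let $\cC_h(G)$ be the class of $G$-processes $\mu$ over the Cantor set with the following properties.
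\begin{enumerate}[label=(\roman*)]
\item $\mu$ is essentially free and uniformly mixing.
\item For every sofic approximation to $G$, the sofic entropy and the model-measure sofic entropy of $\mu$ equal $h$, and every nontrivial factor of $\mu$ has positive lower model-measure sofic entropy.
\item $\mu$ is not a factor of any Bernoulli shift.
\end{enumerate}
If $G$ is not sofic then (ii) is vacuous.

\begin{theorem}\label{thmA}
Let $G$ be a countably infinite group and let $h\in(0,\infty]$. Then $\cC_h(G)$ contains a family of cardinality continuum, no member of which is a factor of the product of another member with a Bernoulli shift. If $h<\infty$, each member is isomorphic to a process with finite state space.
\end{theorem}

The hypothesis on $G$ cannot be weakened, since every action of a finite group is a factor of a Bernoulli shift. Our second theorem measures how complicated $\cC_h(G)$ is.

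\begin{theorem}\label{thmB}
Let $G$ be a countably infinite group and let $h\in(0,\infty]$.
\begin{enumerate}[label=(\alph*)]
\item For every analytic quasi-order $\preceq$ on a standard Borel space there is a Borel map $x\mapsto\mu_x$ with values in $\cC_h(G)$ such that $x\preceq y$ if and only if $\mu_x$ is a factor of $\mu_y$. In particular, every analytic equivalence relation is Borel reducible to weak isomorphism on $\cC_h(G)$.
\item For every analytic subset $B$ of a standard Borel space there is a Borel map $x\mapsto(\mu_x,\mu'_x)$ with values in $\cC_h(G)^2$ such that $x\in B$ if and only if $\mu_x$ and $\mu_x'$ are isomorphic. In particular, isomorphism on $\cC_h(G)$ is not Borel.
\item Isomorphism on $\cC_h(G)$ is not classifiable by countable structures.
\end{enumerate}
\end{theorem}

The factor and isomorphism relations are analytic, so (a) and (b) are best possible. For ergodic $\mathbb{Z}$-actions, the analogs of (b) and (c) are theorems of Foreman, Rudolph and Weiss \cite{FRW11} and of Foreman and Weiss \cite{FW04}. Gerber and Kunde \cite{GK23} proved the analog of (b) for $K$-automorphisms, and Gardella and Lupini \cite{GL17} proved it for free weakly mixing actions of nonamenable groups. We know of no earlier form of (a), even for $\mathbb{Z}$, nor of (b) for ergodic actions of a general amenable group. We do not determine the place of isomorphism on $\cC_h(G)$ among orbit equivalence relations; for instance, we do not know whether graph isomorphism reduces to it.

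Both theorems come from one construction. Its input is a \textbf{plan} $(\tau,\theta)$, which consists of a map $\tau:\NN\to\NN\cup\{0\}$ with $\tau(i)<i$ and of numbers $\theta^i_k\in[0,1]$ for $i,k\in\NN=\{1,2,\dots\}$. We call the indices $i$ \textbf{channels} and the indices $k$ \textbf{levels}. The map $\tau$ makes the channels into a forest, in which $\tau(i)$ is the predecessor of $i$ and the channels with $\tau(i)=0$ have depth zero.

\begin{theorem}\label{thmC}
For every $G$ and $h$ as above there is a Borel map $(\tau,\theta)\mapsto\mu_{\tau,\theta}$ from plans to $G$-processes satisfying (i) and (ii). If $h<\infty$, each $\mu_{\tau,\theta}$ is isomorphic to a process with finite state space.
\end{theorem}

A \textbf{colored forest} is a map $\tau$ as above together with a map $\chi:\NN\to\NN$. It defines a plan in which $\theta^i_k=1$ if $k\equiv 2^{\chi(i)}\pmod{2^{\chi(i)+1}}$ and $\theta^i_k=0$ otherwise. A \textbf{homomorphism} from $(\tau',\chi')$ to $(\tau,\chi)$ is a map $\beta:\NN\to\NN$ with $\tau\beta=\beta\tau'$ and $\chi\beta=\chi'$. Throughout we set $\beta(0)=0$.

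\begin{theorem}\label{thmD}
Let $\mu=\mu_{\tau,\theta}$ and $\mu'=\mu_{\tau',\theta'}$ be processes from the construction which proves Theorem \ref{thmC}.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $\beta:\NN\to\NN$ is injective, $\tau\beta=\beta\tau'$, and $\sum_k|\theta^{\beta(i)}_k-\theta'^i_k|<\infty$ for each $i$. Then $\mu'$ is a factor of $\mu$. If $\beta$ is bijective, they are isomorphic.
\item Suppose that for some $i$ there are infinitely many $k$ such that $\theta'^i_k=1$ and $\theta^j_k=0$ for all $j$. Then $\mu'$ is not a factor of the product of $\mu$ with a Bernoulli shift.
\item Suppose that the plans come from colored forests, and that any two channels of the same color, in either forest, have the same depth. If $\mu'$ is a factor of the product of $\mu$ with a Bernoulli shift, then there is a homomorphism from $(\tau',\chi')$ to $(\tau,\chi)$.
\end{enumerate}
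\end{theorem}

The processes are built on a random hierarchy of finite subsets of $G$. Each set carries a label, which it distributes among its children by Shamir's secret sharing scheme \cite{Sha79}. A few children know nothing about the label, and this gives uniform mixing. On the other hand, a small proportion of the children confine the label to a short list, even in the presence of errors. This is list recovery for Reed--Solomon codes, as in \cite{GuSu99}. We show that a random variable of large entropy cannot be computed so robustly from independent variables of small influence.

The construction has a classical counterpart in the split-word processes of Smorodinsky \cite{Smo98}, and the use of stability under noise as an obstruction is in the spirit of Tsirelson \cite{Tsi97}. The passage from independence on separated sets to completely positive entropy follows \cite{Ke14,AB}. The proof of Theorem \ref{thmB} uses a theorem of Louveau and Rosendal \cite{LR05}, a parity device from \cite{FRW11}, and Hjorth's theory of turbulence \cite{Hj00}.

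\section{Preliminaries}

\subsection{Notation}

Logarithms are to base $2$. We write $\rH$ for Shannon entropy, $\rI$ for mutual information, and $\rH(p)$ for the entropy of $(p,1-p)$. The group acts on $A^G$ by $(g\cdot x)(f)=x(fg)$. Our state spaces are products $A=\prod_{r\geq1}A_r$ of finite sets, with the metric $\sum_r2^{-r}1_{\{x_r\neq x'_r\}}$. An \textbf{observable} is a measurable function on $A^G$ with finite range. It is \textbf{local} if it depends on finitely many coordinates at finitely many sites. For an observable $\psi$ we let $\psi(g)$ denote the random variable $x\mapsto\psi(g\cdot x)$.

A process is \textbf{uniformly mixing} if for each observable $\phi$ and each $\epsilon>0$ there is a finite $K\subseteq G$ such that
\[\rH\big((\phi(g))_{g\in S}\big)\geq|S|(\rH(\phi)-\epsilon)\]
whenever $S$ is finite and $s_1s_2^{-1}\notin K$ for all distinct $s_1,s_2\in S$.

Let $\Sigma=(\sigma_n:G\to\mathrm{Sym}(V_n))$ be a sofic approximation. For $x\in A^{V_n}$ and $v\in V_n$ put $\Pi_vx=(x(\sigma_n^g\cdot v))_{g\in G}$. Measures $\nu_n$ on $A^{V_n}$ \textbf{converge locally and empirically} to a process $\nu$ if two conditions hold for each weak star neighborhood $\mathcal{O}$ of $\nu$. First, $(\Pi_v)_*\nu_n\in\mathcal{O}$ for all but $o(|V_n|)$ vertices $v$. Second, $|V_n|^{-1}\sum_v\delta_{\Pi_vx}\in\mathcal{O}$ with $\nu_n$-probability tending to $1$. In this case the lower model-measure sofic entropy satisfies
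\begin{equation}\label{eq:hq}
\underline{\mathrm{h}}^{\mathrm{q}}_\Sigma(\nu)\geq\sup_{\epsilon,\delta>0}\liminf_{n\to\infty}\frac1{|V_n|}\log\mathrm{cov}_{\epsilon,\delta}(\nu_n).
\end{equation}
Here $\mathrm{cov}_{\epsilon,\delta}(\nu_n)$ is the least size of a set whose $\delta$-neighborhood in the averaged metric has measure greater than $1-\epsilon$. We also use that $\underline{\mathrm{h}}^{\mathrm{q}}_\Sigma\leq\mathrm{h}^{\mathrm{q}}_\Sigma\leq\mathrm{h}_\Sigma$ are isomorphism invariants \cite{Aus16}, and that the sofic entropy $\mathrm{h}_\Sigma$ is at most the Shannon entropy of any countable generating partition \cite{Bow10,KeLi11}.

\subsection{Some information theoretic estimates}

Suppose that $\Theta$ takes at most $2^b$ values, and that with probability at least $1-\epsilon$ it lies in an $\cA$-measurable random set of size at most $\Lambda$. Conditioning on whether it does so gives
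\begin{equation}\label{eq:list}
\rH(\Theta|\cA)\leq1+\log\Lambda+\epsilon b.
\end{equation}
Conversely, suppose $\rH(\Theta|\cA)\leq\epsilon^2c$. The values of conditional probability at least $2^{-\epsilon c}$ form an $\cA$-measurable set of size at most $2^{\epsilon c}$. By Markov's inequality this set contains $\Theta$ with probability at least $1-\epsilon$.

If $Y$ is a sum of independent random variables with values in $[0,a]$, then the inequality $\exp(t)\leq1+2t$ on $[0,1]$ gives the Chernoff bound
\begin{equation}\label{eq:chernoff}
\PP(Y\geq T)\leq\exp\big((2\,\mathbb{E}Y-T)/a\big).
\end{equation}

\begin{lemma}\label{lem:cov}
Let $\nu_n$ converge locally and empirically to $\nu$, and let $\nu_n^{(r)}$ be the image of $\nu_n$ when only the first $r$ coordinates are kept at each vertex. Then $\underline{\mathrm{h}}^{\mathrm{q}}_\Sigma(\nu)\geq\liminf_n\rH(\nu_n^{(r)})/|V_n|$.
\end{lemma}

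\begin{proof}
Let $b=\log|A_1\times\dots\times A_r|$ and let $2^r\delta<1/2$. Two configurations at distance at most $\delta$ have the same first $r$ coordinates outside a set of $2^r\delta|V_n|$ vertices. So (\ref{eq:list}) gives
\[\rH(\nu_n^{(r)})\leq1+\log\mathrm{cov}_{\epsilon,\delta}(\nu_n)+|V_n|\big(\rH(2^r\delta)+2^r\delta b+\epsilon b\big).\]
Apply (\ref{eq:hq}) and let $\epsilon$ and $\delta$ tend to zero.
\end{proof}

All random variables in the next two lemmas have finite range. The first is a form of the inequalities of Han and Shearer.

\begin{lemma}\label{lem:erase}
Let $C,Y_1,\dots,Y_r$ be independent and let $\Theta$ be arbitrary. Let $\cE\subseteq\{1,\dots,r\}$ be independent of all of these and contain each index independently with probability $\epsilon$. Then
\[\epsilon\,\rH(\Theta|C)\leq\rH\big(\Theta\,|\,C,\cE,(Y_x)_{x\notin\cE}\big).\]
\end{lemma}

\begin{proof}
For a fixed set $E$, the chain rule and independence give
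\[\rI\big(\Theta;(Y_x)_{x\notin E}|C\big)=\sum_{x\notin E}\rI\big(\Theta;Y_x|C,(Y_y)_{y<x,\,y\notin E}\big)\leq\sum_{x\notin E}\rI\big(\Theta;Y_x|C,(Y_y)_{y<x}\big).\]
The average of the last sum over $E=\cE$ is $(1-\epsilon)\rI(\Theta;Y_1,\dots,Y_r|C)$, which is at most $(1-\epsilon)\rH(\Theta|C)$.
\end{proof}

\begin{lemma}\label{lem:index}
Let $\Theta$ and $U$ be random variables and let $\cB$ be a $\sigma$-algebra. Suppose that for each value $u$ of $U$ we have random variables $X_u$ and $C_u$ such that $X_u$ is conditionally independent of $\cB$ given $C_u$. Then
\[\rH(\Theta|U,C_U)\leq\rH(\Theta|U,C_U,X_U)+\rH(\Theta|\cB)+\rH(U)+2.\]
\end{lemma}

\begin{proof}
We have $\rI(\Theta;X_U|U,C_U)\leq\rI(\cB;X_U|U,C_U)+\rH(\Theta|\cB)$. Put $q_u=\PP(U=u)$. Then
\[q_u\,\rI(\cB;X_u|C_u,\{U=u\})\leq\rI(\cB;X_u|C_u,1_{\{U=u\}})\leq\rI(\cB;X_u|C_u)+\rH(q_u)=\rH(q_u).\]
Summing over $u$ gives $\rI(\cB;X_U|U,C_U)\leq\sum_u\rH(q_u)\leq\rH(U)+2$.
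\end{proof}

\section{Hierarchies of codes on a group}\label{sec:con}

\subsection{Scales and codes}

Fix an integer $\kappa\geq20$ and put
\[n_k=2^{(k+\kappa)!},\quad p_k=\frac{k}{n_k},\quad t_k=n_{k-1}^3,\quad s_k=n_{k-1}^4,\quad b_k=n_k^{1/4},\quad N_k=n_1\cdots n_k.\]
We have $t_kb_{k-1}\leq s_k\leq b_k$, $\log n_k\leq s_{k-1}$ and $N_k\leq n_k^2$. As $k\to\infty$, the numbers $k$, $N_{k-1}$, $t_k$ and $s_k$ are all $n_k^{o(1)}$, and
\[t_kb_{k-1}=o(s_k),\qquad\log n_k=o(s_{k-1}).\]
For each $k\geq1$ choose an ordered set $F_k\subseteq G$ of size $n_k$ containing $1_G$, and let $M_k=F_k\cdots F_1$. This is the only place where we need $G$ to be infinite.

Let $c$ be $s_{k-1}$ or $b_{k-1}$. Identify $\{0,1\}^c$ with the field $\mathbb{F}_{2^c}$ so that the zero string is $0$, and regard $F_k$ as a subset of this field by a fixed injection. A \textbf{mask} of level $k$ is a vector $m\in\mathbb{F}_{2^c}^{t_k}$. It is \textbf{short} if $c=s_{k-1}$ and \textbf{long} if $c=b_{k-1}$. Given a mask $m$ and a binary string $z$, pad $z$ with zeros, cut it into blocks $z_0,z_1,\dots$ of length $c$, and form the polynomial
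\[P_{m,z}(X)=\sum_{r=0}^{t_k-1}m_rX^r+X^{t_k}\sum_rz_rX^r.\]
It determines $z$ among strings of the same length. If the nonzero bits of $z$ lie in the first $L$ places, its degree is less than $t_k+\lceil L/c\rceil$. If $z$ is fixed and $m$ is uniform, then by interpolation its values at any $t_k$ or fewer points are independent and uniform.

\subsection{The process}

The \textbf{noise} consists of independent random variables $\xi_k(g)$ for $k\geq0$ and $g\in G$. The variable $\xi_0(g)$ has a law $\eta$ on $\{0,1\}^\NN$. For $k\geq1$, the variable $\xi_k(g)$ equals a symbol $*$ with probability $1-p_k$. Otherwise $g$ is called a \textbf{root} of level $k$, and $\xi_k(g)$ is a uniformly random tuple consisting of
\begin{itemize}
\item a \textbf{switch} $w_k(g)\in\{1,\dots,2^k\}$;
\item for each channel $i\leq k$, a short mask and a long mask of level $k$;
\item for each channel $i\leq k$, a short \textbf{spare} in $\{0,1\}^{s_k}$ and a long spare in $\{0,1\}^{b_k}$.
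\end{itemize}
We have $\sum_{k\geq1}\rH(\xi_k(g))\leq\sum_{k\geq1}(\rH(p_k)+5kp_kb_k)$, which tends to zero as $\kappa\to\infty$. So we can choose $\kappa$ and $\eta$ with
\begin{equation}\label{eq:h}
\sum_{k\geq0}\rH(\xi_k(g))=h,
\end{equation}
and with $\eta$ finitely supported if $h<\infty$. The rest of this section is valid for any $\eta$.

Let $R_k$ be the set of roots of level $k$, and put $R_0=G$. If $F_kg$ meets $R_k$, let $f$ be the first element of $F_k$ with $fg\in R_k$. We call $\pi_k(g)=fg$ the \textbf{parent} of $g$ at level $k$, and $f$ its \textbf{address}. Otherwise $\pi_k(g)$ is undefined. The \textbf{children} of $u\in R_k$ are the $v\in R_{k-1}$ with $\pi_k(v)=u$. They have distinct addresses. Define \textbf{ancestors} by $a_0(g)=g$ and $a_k(g)=\pi_k(a_{k-1}(g))\in M_kg$. Since the sets $R_k$ are independent and $(1-p_k)^{n_k}\leq\exp(-k)$, we have
\begin{equation}\label{eq:alive}
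\PP(a_k(g)\text{ is defined})\geq1-\sum_{j\geq1}\exp(-j)>0.4.
\end{equation}

Now fix a plan $(\tau,\theta)$. In each channel $i\leq k$, every $v\in R_k$ carries a \textbf{short label} $\alpha^i_k(v)\in\{0,1\}^{s_k}$ and a \textbf{long label} $\lambda^i_k(v)\in\{0,1\}^{b_k}$. Its \textbf{message} in that channel is the concatenation
\[z^i_k(v)=\alpha^i_k(v)\,\alpha^{\tau(i)}_k(v)\,\lambda^i_k(v),\]
where $\alpha^0_k(v)$ is the zero string of length $s_k$. The labels obey the following rule.

\begin{quote}
In channel $i\leq k$, a root $v\in R_k$ \textbf{receives} a short string and a long string. If $v$ has a parent $u=fv\in R_{k+1}$, these are the values $P_{m,z}(f)$, where $z=z^i_{k+1}(u)$ and $m$ is the short or the long mask of $u$ in channel $i$. If $v$ has no parent, they are its spares in channel $i$. The label $\alpha^i_k(v)$ is the short string. The label $\lambda^i_k(v)$ is the long string if $w_k(v)\leq2^k\theta^i_k$, and is zero otherwise.
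\end{quote}

Let $D_k(g)$ consist of $\xi_k(g)$ and the labels of level $k$ at $g$, with $D_k(g)=*$ if $g\notin R_k$ and with $D_0=\xi_0$. For fixed maps $\Psi_k$, the rule takes the form
\begin{equation}\label{eq:rule}
D_k(g)=\Psi_k\big(\xi_k(g),(D_{k+1}(fg))_{f\in F_{k+1}}\big).
\end{equation}
Let $\oD_k(g)$ be $D_k(g)$ with the spares deleted. The right side of (\ref{eq:rule}) uses $D_{k+1}$ only through $\oD_{k+1}$. An array $D=(D_k(g))$ is a point of $A^G$, where $A=\prod_rA_r$ and $A_r$ records the $r$th bit of $\xi_0$ and the value of $D_r$. This $A$ is a Cantor set which does not depend on the plan.

\begin{definition}
A random array $D$ is \textbf{$K$-correct} if its noise of levels at most $K$ has the law prescribed above and is independent of $(D_k)_{k>K}$, and (\ref{eq:rule}) holds for all $k\leq K$. It is \textbf{correct} if it is $K$-correct for every $K$.
\end{definition}

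Note that a $K$-correct array is also $(K-1)$-correct.

\begin{lemma}\label{lem:window}
Let $D$ be $(k+1)$-correct and let $W\subseteq G$ have at most $t_{k+1}$ elements.
\begin{enumerate}[label=(\alph*)]
\item Fix a channel $i\leq k$ and one of the two types, short or long. Let $\cG$ be generated by $(D_j)_{j\geq k+2}$ and all the noise of levels at most $k+1$, except for the masks of level $k+1$ and the spares of level $k$ which have that channel and type. Given $\cG$, the strings of that channel and type received by the points of $W\cap R_k$ are independent and uniform.
\item The variables $\oD_k(g)$, $g\in W$, are independent, with a common law depending only on $k$ and $\theta$. They are jointly independent of the noise of levels less than $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The root sets and all labels of level $k+1$ are $\cG$-measurable. Given $\cG$, the excluded masks and spares are independent and uniform. Each parent has at most $t_{k+1}$ children in $W$, at distinct addresses, so (a) follows by interpolation.

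The received strings of every other channel or type are $\cG$-measurable. Hence all the strings received in $W$ are independent and uniform, given $R_k$, the switches and masks of level $k$, and the noise of lower levels. This implies (b).
\end{proof}

\begin{lemma}\label{lem:local}
For each local observable $\psi$ there are an integer $K$, a finite set $Q\subseteq G$ and a function $\Gamma$ such that every $K$-correct array satisfies
\[\psi=\Gamma\big((\xi_k|_Q)_{k\leq K},D_{K+1}|_Q\big),\]
and such that the law of $\Gamma((\xi_k|_Q)_{k\leq K},y)$ is the same for all fixed $y$.
\end{lemma}

\begin{proof}
Let $\psi$ depend on the sites in a finite set $E$. Choose $k$ larger than all levels used by $\psi$ and such that $|E|N_k\leq t_{k+1}$. Put $K=k+1$ and $Q=M_{K+1}E$. Iterating (\ref{eq:rule}) produces $\Gamma$. It also shows that $\psi$ is a function of $\oD_k$ and the noise of levels less than $k$, both restricted to $M_kE$. Apply Lemma \ref{lem:window}(b) to arrays in which $D_{K+1}$ is deterministic.
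\end{proof}

We obtain a $K$-correct array by setting $D_k\equiv*$ for $k>K$ and applying (\ref{eq:rule}) downwards. By Lemma \ref{lem:local}, once $K$ is large a given local observable has the same law under all $K$-correct arrays. So the laws of these truncations converge as $K\to\infty$. Correctness is a condition on the laws of local observables, so the limit is correct, and it is the only correct law. We define $\mu_{\tau,\theta}$ to be this law. Uniqueness makes it shift-invariant. The law of a local observable depends on only finitely many of the integers $\tau(i)$ and $\lfloor2^k\theta^i_k\rfloor$, so the map $(\tau,\theta)\mapsto\mu_{\tau,\theta}$ is Borel.

We will also need an instance of the mass transport principle.

\begin{lemma}\label{lem:mtp}
Let $D$ be correct and let $Z\subseteq G$ be a random set such that the law of $(D,Z)$ is shift-invariant. Call $u\in R_k$ poor if fewer than $L$ of its children lie in $a_{k-1}(Z)$. Then
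\[\PP\big(1_G\in Z\text{, and }a_k(1_G)\text{ is defined and poor}\big)\leq p_kLN_{k-1}.\]
\end{lemma}

\begin{proof}
Split the event according to the value $u$ of $a_k(1_G)$, and translate each piece by $u^{-1}$. The probability becomes the expected number of $g\in Z$ such that $a_k(g)=1_G$ and $1_G$ is poor. This number is zero unless $1_G\in R_k$. It is at most $LN_{k-1}$, because each child is the ancestor of at most $N_{k-1}$ sites.
\end{proof}

\section{Proof of Theorem \ref{thmC}}

Write $\mu=\mu_{\tau,\theta}$. It is essentially free because it has the nontrivial Bernoulli factor $\xi_1$.

Let $\psi$ be local, let $K$ and $Q$ be as in Lemma \ref{lem:local}, and let $S$ be a finite set such that the translates $Qg$, $g\in S$, are disjoint. Given $D_{K+1}$, the variables $\psi(g)$ for $g\in S$ are independent and each has the law of $\psi$. So they are independent unconditionally. For any observable $\phi$ we then have
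\[\rH\big((\phi(g))_{g\in S}\big)\geq|S|\big(\rH(\psi)-\rH(\psi|\phi)\big)=|S|\big(\rH(\phi)-\rH(\phi|\psi)\big).\]
We can choose $\psi$ to make $\rH(\phi|\psi)$ as small as we like. Thus $\mu$ is uniformly mixing, and in particular ergodic.

Suppose $h<\infty$. For any $K$, the noise at $1_G$ together with the labels at $1_G$ of levels at least $K$ defines a generating partition, by (\ref{eq:rule}). It is countable modulo null sets since $\sum p_k<\infty$. Its entropy is at most
\begin{equation}\label{eq:upper}
h+\sum_{k\geq K}2kp_kb_k,
\end{equation}
which tends to $h$ as $K\to\infty$. Seward \cite{Sew15} proved that an ergodic action with a countable generating partition of finite entropy has a finite generating partition. This gives the last assertion of the theorem.

It remains to prove (ii). Fix a sofic approximation $\Sigma$. Place independent noise of levels at most $n$ on the vertices of $V_n$, set $D_k\equiv*$ for $k>n$, and define downwards
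\[D_k(v)=\Psi_k\big(\xi_k(v),(D_{k+1}(\sigma_n^f\cdot v))_{f\in F_{k+1}}\big).\]
Let $\mu_n$ be the law of this configuration on $A^{V_n}$. The next lemma is an exact version of the uniform model-mixing of \cite{AB}.

\begin{lemma}\label{lem:model}
For each local observable $\psi$ there are a finite $Q\subseteq G$ and sets $W_n\subseteq V_n$ with $|W_n|=(1-o(1))|V_n|$ which have the following property. If $S\subseteq W_n$ and the sets $\sigma_n^Q\cdot v$, $v\in S$, are disjoint, then under $\mu_n$ the variables $\psi\circ\Pi_v$, $v\in S$, are independent and have the law $\psi_*\mu$. Consequently $\mu_n$ converges locally and empirically to $\mu$.
\end{lemma}

\begin{proof}
Take $K$, $Q$ and $\Gamma$ from the proof of Lemma \ref{lem:local}, and let $n\geq K$. Let $W_n$ be the set of $v$ such that $g\mapsto\sigma_n^g\cdot v$ is injective on $Q$ and $\sigma_n^f\sigma_n^g\cdot v=\sigma_n^{fg}\cdot v$ for all $g\in Q$ and $f\in F_1\cup\dots\cup F_{K+1}$. For $v\in W_n$, the variable $\psi\circ\Pi_v$ is obtained by applying $\Gamma$ to the noise of levels at most $K$ and to $D_{K+1}$, both read on $\sigma_n^Q\cdot v$. Conditioning on $D_{K+1}$ proves the first assertion, and local convergence follows. Each set $\sigma_n^Q\cdot v$ meets at most $|Q|^2$ such sets, so Chebyshev's inequality gives empirical convergence.
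\end{proof}

For $n\geq r$, the first $r$ coordinates under $\mu_n$ determine $\xi_1,\dots,\xi_r$ and the first $r$ bits of $\xi_0$, and these are independent across vertices. Lemma \ref{lem:cov} and (\ref{eq:h}) therefore give $\underline{\mathrm{h}}^{\mathrm{q}}_\Sigma(\mu)\geq h$. By (\ref{eq:upper}) we have $\mathrm{h}_\Sigma(\mu)\leq h$. So all the entropies of $\mu$ equal $h$.

Any nontrivial factor of $\mu$ is isomorphic to the law $\nu$ of $(\phi(g))_{g\in G}$ for some measurable map $\phi=(\phi^1,\phi^2,\dots):A^G\to\{0,1\}^\NN$ with $h_0=\rH(\phi^1)>0$. Choose local observables $\psi_m=(\psi_m^1,\dots,\psi_m^m,0,0,\dots)$ which converge to $\phi$ in probability. Let $\nu_{n,m}$ be the law of $(\psi_m\circ\Pi_v)_{v\in V_n}$ under $\mu_n$.

Fix $m$. At all but $o(|V_n|)$ vertices, a given local observable of this new configuration agrees with a fixed local observable of the old one. So $\nu_{n,m}$ converges locally and empirically to the law of $(\psi_m(g))_{g\in G}$. These laws converge to $\nu$ as $m\to\infty$.

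Choose $m_0$ such that $\rH(\psi^1_{m_0})\geq2h_0/3$ and $\rH(\psi^1_{m_0}|\psi^1_m)\leq h_0/3$ for all $m\geq m_0$. Apply Lemma \ref{lem:model} to $\psi^1_{m_0}$. A greedy choice gives sets $S_n\subseteq W_n$ with $|S_n|\geq|W_n|/|Q|^2$ on which the variables $\psi^1_{m_0}\circ\Pi_v$ are independent. For fixed $m\geq m_0$, the pair $(\psi^1_{m_0},\psi^1_m)\circ\Pi_v$ has the law of $(\psi^1_{m_0},\psi^1_m)$ for all but $o(|V_n|)$ vertices, by the same lemma. Hence
\[\rH(\nu^{(1)}_{n,m})\geq\rH\big((\psi^1_{m_0}\circ\Pi_v)_{v\in S_n}\big)-\sum_{v\in S_n}\rH\big(\psi^1_{m_0}\circ\Pi_v\,|\,\psi^1_m\circ\Pi_v\big)\geq\Big(\frac{h_0}{3|Q|^2}-o(1)\Big)|V_n|.\]
The set $Q$ does not depend on $m$. If $m_n\to\infty$ slowly enough, then $\nu_{n,m_n}$ satisfies the same bound and converges locally and empirically to $\nu$. Lemma \ref{lem:cov} now gives $\underline{\mathrm{h}}^{\mathrm{q}}_\Sigma(\nu)\geq h_0/(3|Q|^2)>0$. \qed

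\section{Proof of Theorem \ref{thmD}}

\subsection{Constructing factor maps}

\begin{proof}[Proof of part (a)]
For each $k$ choose a permutation $\beta_k$ of $\{1,\dots,k\}$ which agrees with $\beta$ at every $i\leq k$ with $\beta(i)\leq k$. Let $D$ have law $\mu$. Define new noise $\xi'$ by keeping $\xi_0$, the roots and the switches, and giving channel $i$ at level $k$ the masks and spares of channel $\beta_k(i)$.

Fix $v\in R_k$ and a channel $i\leq k$. For large $K$, give each root of level $K$, in each channel $j\leq i$, the labels which it has in channel $\beta(j)$ of $D$. Then apply the rule for $(\tau',\theta')$ with noise $\xi'$, down to level $k$. The resulting labels at $v$ depend only on the data along the chain of successive parents of $v$. We claim that almost surely they are eventually independent of $K$.

This is clear if the chain terminates. Otherwise let $u_K$ be its member of level $K$. Given the root sets, the switch at $u_K$ is uniform. So the conditions $w_K(u_K)\leq2^K\theta'^j_K$ and $w_K(u_K)\leq2^K\theta^{\beta(j)}_K$ disagree with probability at most $|\theta'^j_K-\theta^{\beta(j)}_K|+2^{-K}$. By the Borel--Cantelli lemma, they agree for all $j\leq i$ once $K$ is large. Also $\beta_K=\beta$ on $\{1,\dots,i\}$ for large $K$, and $\tau\beta=\beta\tau'$. Hence one step of the new rule from $u_{K+1}$ reproduces the labels of $D$ at $u_K$, and the claim follows.

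The limiting labels and $\xi'$ form an array $D'$, which is an equivariant function of $D$ and obeys the rule for $(\tau',\theta')$. Its noise of levels at most $K$ is a rearrangement of that of $D$, and $(D'_k)_{k>K}$ is a function of $(D_k)_{k>K}$. So $D'$ is correct and has law $\mu'$.

Now let $\beta$ be bijective, and apply the same construction to $D'$ using $\beta^{-1}$ and the $\beta_k^{-1}$. This restores the original noise. In any finite set of channels it also restores the original labels at all sufficiently high members of each infinite chain. By (\ref{eq:rule}) it restores $D$.
\end{proof}

\subsection{Locating the entropy of a label}

For the rest of this section, suppose that $\mu'$ is a factor of the product of $\mu$ with a Bernoulli shift. We absorb the Bernoulli shift into $\xi_0$ by changing $\eta$. Thus $D$ is a correct array for $(\tau,\theta)$, and $D'$ is an equivariant function of $D$ which is correct for $(\tau',\theta')$. Objects belonging to $D'$ carry primes. We allow $D'$ to be built from different sets $F'_k$ of size $n_k$, with products $M'_k$.

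Let $\Theta^i_k(g)$ be the pair of labels $(\alpha'^i_k,\lambda'^i_k)$ at the ancestor $a'_k(g)$, or $*$ if this ancestor is undefined. Put $\Theta^i_k=\Theta^i_k(1_G)$. This variable takes at most $2^{3b_k}$ values. By (\ref{eq:alive}) and Lemma \ref{lem:window}(a) with $W=M'_k$,
\begin{equation}\label{eq:big}
\rH(\Theta^i_k)\geq0.4\,b_k\qquad\text{whenever }\theta'^i_k=1\text{ and }k\geq i.
\end{equation}
Write $\oD^J_k$ for $\oD_k$ with all channels greater than $J$ deleted. Asymptotic notation now refers to $k\to\infty$. The next proposition is the main step. It says that almost all the entropy of $\Theta^i_k$ comes from a few roots of $D$ of the same level.

\begin{proposition}\label{prop:loc}
Fix a channel $i$ and $\delta>0$. There are $J\in\NN$ and sets $\Delta_k\subseteq G$ with $|\Delta_k|\leq n_k^{6/5+o(1)}$ such that
\[\rH(\Theta^i_k\,|\,U,B_U)\leq(6\delta+o(1))\,b_k.\]
Here $U=a'_k(1_G)$ and $B_u=(\oD^J_k(xu))_{x\in\Delta_k}$. When the ancestor is undefined we take $U=*$ and let $B_*$ be constant.
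\end{proposition}

\begin{proof}
Put $T_k=n_k^{9/10}$.

\emph{Step 1: decoding.} Suppose we are given sets $L(f)\subseteq\{0,1\}^{s_{k-1}}$ for $f\in F'_k$, each of size at most $n_{k-1}^2$. Consider the polynomials $P_{m,z}$, with $m$ a short mask of level $k$ and $z$ of length $2s_k+b_k$, such that $P_{m,z}(f)\in L(f)$ for at least $T_k$ addresses $f$. For large $k$ they have degree less than $b_k$, so any two of them agree at fewer than $b_k$ addresses. If there were $r=\lceil n_k^{1/5}\rceil$ of them, then counting pairs $(f,P_{m,z}(f))$ by inclusion and exclusion would give
\[rT_k-r^2b_k\leq n_kn_{k-1}^2.\]
This is false for large $k$. Let $\Dec_k(L)$ be the set of pairs formed by the first $s_k$ bits and the last $b_k$ bits of the strings $z$ which occur. We have shown that $|\Dec_k(L)|\leq n_k$ for large $k$.

Choose $j\geq i$ so that this bound holds for all $k>j$ and so that $\sum_{k>j}2p_kT_kN_{k-1}<\delta$. Choose a local observable $y$ of $D$, with values in $\{0,1\}^{s_j}$, such that
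\[\PP\big(a'_j(1_G)\text{ is defined and }y\neq\alpha'^i_j(a'_j(1_G))\big)<\delta.\]
Let $y$ depend only on sites in the finite set $E$ and on levels less than $J$. For $v\in G$ define
\[L_j(v)=\{y(g):g\in(M'_j)^{-1}v\}.\]
For $k>j$ let $L_k(v)$ be the set of first components of $\Dec_k\big((L_{k-1}(f^{-1}v))_{f\in F'_k}\big)$. Then $|L_k(v)|\leq n_k^2$ for all $k\geq j$, and $L_k(v)$ is a function of the values of $y$ on $(M'_k)^{-1}v$.

Let $Z_j$ be the set of $g$ such that $a'_j(g)$ is defined and $y(g)=\alpha'^i_j(a'_j(g))$. For $k>j$, call $u\in R'_k$ \textbf{rich} if at least $2T_k$ of its children lie in $a'_{k-1}(Z_{k-1})$. Let $Z_k$ be the set of $g\in Z_{k-1}$ such that $a'_k(g)$ is defined and rich. Induction on $k$ shows that $\alpha'^i_k(v)\in L_k(v)$ for every $v\in a'_k(Z_k)$, and that
\begin{equation}\label{eq:rich}
\begin{gathered}
\text{if }u\in R'_k\text{ is rich, then its short polynomial in channel }i\\
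\text{takes a value in }L_{k-1}(f^{-1}u)\text{ at }2T_k\text{ or more addresses }f.
\end{gathered}
\end{equation}
Applying Lemma \ref{lem:mtp} at each of the levels $j+1,\dots,k$ gives
\begin{equation}\label{eq:poor}
\PP(U\text{ is defined and not rich})\leq\PP(U\text{ is defined and }1_G\notin Z_k)\leq2\delta.
\end{equation}

\emph{Step 2: dependence on $D$.} Let $k$ be large, write $n=n_k$, and put $Q=M_{k-1}E(M'_{k-1})^{-1}$. Then $|Q|=n^{o(1)}$. Let $Y_x$ be the noise of $D$ of levels less than $k$ at $x$, keeping only those bits of $\xi_0$ which $y$ uses. By (\ref{eq:rule}), the list $L_{k-1}(v)$ is computed from the following data for $x\in Qv$: the variable $Y_x$, the parent $\pi_k(x)$ or the fact that there is none, and $\oD^J_k(\pi_k(x))$.

Put $W=F_kQ(F'_k)^{-1}$, so that $|W|\leq n^2|Q|\leq t_{k+1}$. Let $\Delta_k$ be the set of $x\in W$ which belong to $F_kQf^{-1}$ for more than $n^{4/5}$ elements $f\in F'_k$. Counting pairs $(x,f)$ gives $|\Delta_k|\leq n^{6/5}|Q|$.

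Fix $u\in G$, and consider the variables
\[Y_x\quad\big(x\in Q(F'_k)^{-1}u\big)\qquad\text{and}\qquad\oD^J_k(x)\quad\big(x\in(W\setminus\Delta_k)u\big).\]
Call these \textbf{erasable}. By Lemma \ref{lem:window}(b), they and $B_u$ are jointly independent. Say that an address $f\in F'_k$ \textbf{relies} on $Y_x$ for each $x\in Qf^{-1}u$, and also on $\oD^J_k(\pi_k(x))$ if the parent of such an $x$ exists and lies outside $\Delta_ku$. For every outcome of $D$, each address relies on at most $2|Q|$ variables, and at most $n^{4/5}$ addresses rely on any one variable.

\emph{Step 3: erasure.} Erase each erasable variable independently with probability $\epsilon=n^{-1/5}$. Replace each erased $Y_x$ by a fixed value and each erased $\oD^J_k(x)$ by $*$. Compute lists $L^*(f)$ from the modified data by the formulas which gave $L_{k-1}(f^{-1}u)$. Deleting roots other than the parent of a site does not change its parent, and deleting roots never creates a parent. Hence $L^*(f)=L_{k-1}(f^{-1}u)$ unless $f$ relies on an erased variable.

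Given $D$, the number of such $f$ is bounded by a sum of independent variables with values in $[0,n^{4/5}]$ and with total mean at most $2\epsilon n|Q|$. By (\ref{eq:chernoff}), the probability that it reaches $T_k$ is at most $\exp(4|Q|-n^{1/10})\leq n^{-3}$.

Let $\widetilde\Theta(u)$ be the pair of labels of $D'$ at $u$ in channel $i$ if $u\in R'_k$ is rich, and $*$ otherwise. The first case has probability at most $p_k$. In that case (\ref{eq:rich}) shows that $\widetilde\Theta(u)\in\Dec_k(L^*)$, outside an event of probability at most $n^{-3}$. So the entropy of $\widetilde\Theta(u)$ given $B_u$, the erased set and the unerased variables is at most
\[\rH(p_k)+p_k\log n+\rH(n^{-3})+3b_kn^{-3}=n^{-1+o(1)}.\]
Lemma \ref{lem:erase} yields $\rH(\widetilde\Theta(u)|B_u)\leq n^{-4/5+o(1)}$, uniformly in $u$.

Finally put $\widetilde\Theta(*)=*$. We have
\[\rH\big(\widetilde\Theta(U)|U,B_U\big)=\sum_{u\in M'_k}\PP(U=u)\,\rH\big(\widetilde\Theta(u)|B_u,\{U=u\}\big)\leq\sum_{u\in M'_k}\rH\big(\widetilde\Theta(u)|B_u\big)\leq n^{1/5+o(1)},\]
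and this is $o(b_k)$. By (\ref{eq:poor}) and (\ref{eq:list}) we have $\rH(\Theta^i_k|\widetilde\Theta(U))\leq1+6\delta b_k$. Adding the two bounds completes the proof.
\end{proof}

\subsection{Essential channels}

For a channel $j$ of $D$, let $\cB_j$ be the $\sigma$-algebra generated by the labels, at all levels and sites, in the channels other than $j$ and its descendants in the forest $\tau$. Here a label has the value $*$ at a site which is not a root. This $\sigma$-algebra is $G$-invariant.

Let $i$ be a channel of $D'$ and let $\cK$ be an infinite set of levels. We call $j$ \textbf{essential for $(i,\cK)$} if $\theta^j_k>0$ for infinitely many $k\in\cK$, and $\rH(\Theta^i_k|\cB_j)/b_k$ does not tend to zero along $\cK$.

\begin{proposition}\label{prop:ess}
Let $\cA$ be a $\sigma$-algebra for which the long labels of all channels essential for $(i,\cK)$ are measurable. Then $\rH(\Theta^i_k|\cA)=o(b_k)$ along $\cK$. In particular, if no channel is essential then $\rH(\Theta^i_k)=o(b_k)$ along $\cK$.
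\end{proposition}

\begin{proof}
Fix $\delta>0$ and apply Proposition \ref{prop:loc}, writing $n=n_k$. Split $B_u$ into $X^1_u,\dots,X^J_u$ and $C_u$. Here $X^j_u$ consists of the long labels in channel $j$, and $C_u$ consists of the root positions, switches, masks and short labels.

Each root contributes $n^{o(1)}$ bits to $C_u$, and the expected number of roots in $\Delta_ku$ is at most $n^{1/5+o(1)}$. By (\ref{eq:chernoff}) and a union bound, with probability at least $1-n^{-3}$ none of the sets $\Delta_ku$ for $u\in M'_k$ contains more than $n^{0.21}$ roots. On this event $C_U$ lies in a fixed set of size at most $2^{n^{0.22}}$, and in all it takes at most $2^{n^2}$ values. Also $\rH(U)\leq\log(N_k+1)$. So (\ref{eq:list}) gives
\begin{equation}\label{eq:small}
\rH(U,C_U)=o(b_k).
\end{equation}

We now delete the inessential $X^j_U$ from the conditioning in Proposition \ref{prop:loc}, one at a time. If $\theta^j_k=0$ for all large $k\in\cK$, then $X^j_U$ is determined by $C_U$ and its deletion costs nothing. For any other inessential $j$ we have $\rH(\Theta^i_k|\cB_j)=o(b_k)$ along $\cK$. Let $\cG$ be the $\sigma$-algebra of Lemma \ref{lem:window}(a) for the long strings in channel $j$.

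The variables $C_u$ and $X^{j'}_u$ for $j'\neq j$ are $\cG$-measurable. So is $\cB_j$. Indeed, all labels of levels greater than $k$ are $\cG$-measurable, and the rule computes the remaining labels of a channel using only that channel and its iterated predecessors. By Lemma \ref{lem:window}(a), the conditional law of $X^j_u$ given $\cG$ is a function of $C_u$. Therefore $X^j_u$ is conditionally independent of $\cB_j$ given $C_u$ and any collection of the other $X^{j'}_u$. By Lemma \ref{lem:index}, deleting $X^j_U$ increases the conditional entropy of $\Theta^i_k$ by $o(b_k)$.

After at most $J$ deletions we find that, along $\cK$,
\[\rH\big(\Theta^i_k\,|\,U,C_U,(X^j_U)_{j\leq J\text{ essential}}\big)\leq(6\delta+o(1))\,b_k.\]
The remaining $X^j_U$ are determined by $\cA$ and $U$. So (\ref{eq:small}) gives $\rH(\Theta^i_k|\cA)\leq(6\delta+o(1))b_k$, and $\delta$ was arbitrary.
\end{proof}

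\begin{proof}[Proof of part (b)]
Let $\cK$ be the set of levels in the hypothesis. No channel is essential for $(i,\cK)$, so Proposition \ref{prop:ess} contradicts (\ref{eq:big}).
\end{proof}

\subsection{Passing from a channel to its predecessor}

Now assume the hypotheses of part (c). Put $\ell^i_k=b_k$ if $\theta'^i_k=1$, and $\ell^i_k=s_k$ if $\theta'^i_k=0$. Let $\Omega^i_k$ be the message $z'^i_k(a'_k(1_G))$, or $*$ if the ancestor is undefined. It determines $\Theta^i_k$, and its nonzero bits lie in the first $3\ell^i_k$ places.

\begin{lemma}\label{lem:climb}
Let $\cA$ be a $G$-invariant $\sigma$-algebra and let $\cK$ be an infinite set of levels. If $\rH(\Theta^i_{k-1}|\cA)=o(\ell^i_{k-1})$ along $k\in\cK$, then $\rH(\Omega^i_k|\cA)=o(\ell^i_k)$ along $k\in\cK$.
\end{lemma}

\begin{proof}
Write $c=\ell^i_{k-1}$ and $\ell=\ell^i_k$. In channel $i$, the labels of length $c$ on the children of a root of level $k$ are values of a single polynomial over $\mathbb{F}_{2^c}$, which determines the message of that root. Its degree is less than $d=t_k+\lceil3\ell/c\rceil$, and $dc\leq4\ell$ for large $k$.

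Fix $\epsilon>0$. For large $k\in\cK$ there is an $\cA$-measurable set $L$ of size at most $2^{\epsilon c}$ which contains $\Theta^i_{k-1}$ with probability at least $1-\epsilon$. Its translates $L(g)$ are $\cA$-measurable as well. Apply Lemma \ref{lem:mtp} to $Z=\{g:\Theta^i_{k-1}(g)\in L(g)\}$, noting that $p_kdN_{k-1}\to0$. Outside an event of probability $\epsilon+o(1)$, either $a'_k(1_G)$ is undefined or it has $d$ children in $a'_{k-1}(Z)$.

In the second case the polynomial is determined by $d$ triples. Each triple consists of an address in $F'_k$, a site $g\in(M'_k)^{-1}M'_k$, and an element of $L(g)$. This confines $\Omega^i_k$ to an $\cA$-measurable set of size at most $1+(n_kN_k^22^{\epsilon c})^d$. Since $\log n_k=o(c)$, the logarithm of this size is at most $(4\epsilon+o(1))\ell$. By (\ref{eq:list}) we get $\rH(\Omega^i_k|\cA)\leq(7\epsilon+o(1))\ell$.
\end{proof}

\begin{proof}[Proof of part (c)]
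Let $\cK_i=\{k:\theta'^i_k=1\}$, which is an arithmetic progression of even numbers. Say that $\cA$ \textbf{captures} $i$ if $\rH(\Theta^i_k|\cA)=o(b_k)$ along $\cK_i$.

Suppose that an invariant $\cA$ captures $i'$, and that $i=\tau'(i')\neq0$. We claim that $\cA$ captures $i$. As $\cK_{i'}$ has bounded gaps, finitely many applications of Lemma \ref{lem:climb} give $\rH(\Omega^{i'}_k|\cA)=o(\ell^{i'}_k)$ along all $k$. For odd $k$ every long label vanishes. So $\Omega^{i'}_k$, which includes the short label of channel $i$, determines $\Theta^i_k$, and $\ell^{i'}_k=\ell^i_k=s_k$. Thus $\rH(\Theta^i_k|\cA)=o(\ell^i_k)$ along odd $k$. One more application of Lemma \ref{lem:climb} gives the same along even $k$, which proves the claim.

Call $j$ essential for $i$ if it is essential for $(i,\cK_i)$. Different colors correspond to disjoint sets of levels. So such a $j$ has the same color as $i$, and hence the same depth. By (\ref{eq:big}) and Proposition \ref{prop:ess}, every $i$ has an essential channel.

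Suppose that $j$ is essential for $i$ and that $\tau'(i')=i$. Then $\cB_j$ does not capture $i$, so by the claim it does not capture $i'$. By Proposition \ref{prop:ess}, some channel $j'$ which is essential for $i'$ must be $j$ or a descendant of $j$. Comparing depths gives $\tau(j')=j$. By recursion on depth we can therefore choose $\beta(i)$ essential for $i$ in such a way that $\tau\beta=\beta\tau'$. This $\beta$ is a homomorphism.
\end{proof}

\begin{remark}
Twisting the action on $\mu'$ by an automorphism $\gamma$ of $G$ amounts to replacing $F'_k$ by $\gamma^{-1}(F'_k)$. So (b) and (c) remain true after such a twist. Part (b) also remains true if $\mu$ is replaced by its countable Cartesian power. Indeed, the observable $y$ involves only $r$ copies for some finite $r$. We let $Y_x$ and $\oD^J_k(x)$ be the tuples formed from those copies. Each address then relies on at most $(r+1)|Q|$ variables, and Proposition \ref{prop:loc} and (\ref{eq:small}) follow as before. Thus the corresponding refinements in \cite{DGRS08,Bur15} also extend to all infinite groups.
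\end{remark}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}

Suppose that a plan has $\theta^1_k=1$ for infinitely many $k$. Compare it, using Theorem \ref{thmD}(b), with a plan in which all the numbers $\theta^j_k$ vanish. We see that its process is not a factor of a Bernoulli shift. By Theorem \ref{thmC}, the process lies in $\cC_h(G)$. This applies to every plan used below.

\begin{proof}[Proof of Theorem \ref{thmA}]
Take a family of continuum many infinite sets $I\subseteq\NN$ with pairwise finite intersections. To $I$ assign the plan with $\tau\equiv0$, $\theta^1_k=1_I(k)$, and $\theta^j_k=0$ for $j>1$. The conclusion follows from Theorems \ref{thmC} and \ref{thmD}(b).
\end{proof}

Each forest in the next proof is an infinite, predecessor-closed subset of a fixed countable forest. Enumerate the fixed forest so that predecessors come first, and list the subset in the induced order. This turns it into a colored forest on $\NN$ in a Borel way.

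\begin{proof}[Proof of Theorem \ref{thmB}]
(a) A tree on $2\times\NN$ is a set of pairs $(u,s)\in2^{<\NN}\times\NN^{<\NN}$ of equal length which is closed under initial segments. For two such trees write $S\leq_{\max}T$ if there is a map $f:\NN^{<\NN}\to\NN^{<\NN}$, preserving length and extension, such that $(u,s)\in S$ implies $(u,f(s))\in T$. Louveau and Rosendal \cite{LR05} proved that every analytic quasi-order is Borel reducible to $\leq_{\max}$. It therefore suffices to treat this quasi-order.

Given $T$, define a forest $\Phi(T)$ with two kinds of vertices. First there are all pairs $(s,r)$ of sequences in $\NN^{<\NN}$ of equal length. The predecessor of a nonempty pair is obtained by removing the last entries, and the color of a pair encodes its length. Second there are the triples $(s,r,u)$ with $(s,r)$ as before and $(u,s)\in T$. The predecessor of a triple is $(s,r)$, and its color encodes $u$. We use disjoint sets of colors for the two kinds. Then color determines depth. Let $\mu_T$ be the process of $\Phi(T)$.

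Suppose that $f$ witnesses $S\leq_{\max}T$. Apply a pairing function $\NN^2\to\NN$ entrywise to $(s,r)$ to get a sequence $\langle s,r\rangle$. The map given by
\[(s,r)\mapsto(f(s),\langle s,r\rangle),\qquad(s,r,u)\mapsto(f(s),\langle s,r\rangle,u)\]
is an injective homomorphism from $\Phi(S)$ to $\Phi(T)$. By Theorem \ref{thmD}(a), $\mu_S$ is a factor of $\mu_T$.

Conversely, suppose that $\mu_S$ is a factor of $\mu_T$. Theorem \ref{thmD}(c) gives a homomorphism from $\Phi(S)$ to $\Phi(T)$. Let $f(s)$ be the first component of the image of $(s,(1,\dots,1))$. Then $f$ preserves length and extension. Considering the images of the triples shows that it witnesses $S\leq_{\max}T$.

(b) The set of trees $T\subseteq\NN^{<\NN}$ with an infinite branch is complete analytic \cite[27.1]{Kec95}, so it suffices to treat this set. Consider the pairs $(m,E)$ with $m\geq0$ and $E$ a finite subset of $T\cap\NN^m$, where we assume that $T$ is nonempty. Give $(m,E)$ the color $m+1$. For $m>0$ let its predecessor be $(m-1,E^-)$, where $E^-$ consists of the sequences of length $m-1$ with an odd number of extensions in $E$. The map $E\mapsto E^-$ preserves symmetric differences and the parity of $|E|$. Let $\Phi_0(T)$ and $\Phi_1(T)$ consist of countably many disjoint copies of the even part and of the odd part of this forest, respectively.

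If $T$ has an infinite branch $x$, then $(m,E)\mapsto(m,E\,\triangle\,\{x|_m\})$ gives an isomorphism from $\Phi_0(T)$ to $\Phi_1(T)$. By Theorem \ref{thmD}(a) their processes are isomorphic.

Conversely, if the processes are isomorphic, then Theorem \ref{thmD}(c) gives a homomorphism from $\Phi_0(T)$ to $\Phi_1(T)$. The image of the branch $(m,\emptyset)_{m\geq0}$ is a branch $(m,E_m)_{m\geq0}$ in which every $|E_m|$ is odd. Then $E_0$ is nonempty and every element of $E_m$ has an extension in $E_{m+1}$. So $T$ has an infinite branch.

(c) For $x\in\mathbb{R}^\NN$ let $\mu_x$ be the process of the plan with $\tau\equiv0$,
\[\theta^1_{2m-1}=1,\qquad\theta^1_{2m}=\min(1,\max(0,x_m)),\]
and $\theta^j_k=0$ for $j>1$. If $x-x'\in\ell^1$, then $\mu_x$ and $\mu_{x'}$ are isomorphic by Theorem \ref{thmD}(a). On the other hand, for a comeager set of pairs $(x,x')$ there are infinitely many $m$ with $x_m<0$ and $x'_m>1$. For these pairs the processes are not isomorphic, by Theorem \ref{thmD}(b).

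The translation action of $\ell^1$ on $\mathbb{R}^\NN$ is turbulent. By Hjorth's theorem \cite[Chapter 3]{Hj00}, any Borel map from $\mathbb{R}^\NN$ to countable structures which sends each orbit into one isomorphism class must send a comeager set into one isomorphism class. A classification by countable structures would thus give a comeager set $C\subseteq\mathbb{R}^\NN$ on which all the $\mu_x$ are isomorphic. This is impossible, since $C\times C$ meets the comeager set of pairs found above.
\end{proof}

\end{document}
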